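\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bF}{\mathbf F}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[The Rank Conjecture in the Stable Range]
{The Rank Conjecture for Products of Spheres in the Stable Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a product of $k$ odd-dimensional spheres whose dimensions differ by a factor less than two, and let $d$ be the number of distinct dimensions. If $p\geq 48\lceil\log_3 d\rceil+60$ and $(\bZ/p)^r$ acts freely on $X$, we show that $r\leq k$. No condition is placed on the number of spheres or on the action on homology. The result follows from a lower bound for the isotropy of an arbitrary action.
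\end{abstract}
\maketitle

\section*{Introduction}

The existence problem for free actions on two spheres, studied by Hambleton and \"Unl\"u \cite{HU}, starts from the bound of Conner \cite{Co} and Heller \cite{He}: the group has rank at most two. With more factors the bound itself is in question. The \emph{rank conjecture} asserts that $r\leq k$ whenever $(\bZ/p)^r$ acts freely on a product of $k$ spheres. VandeBogert \cite{V} has recently proved it for $p=2$. For $p$ odd and spheres of equal dimension it is due to Carlsson \cite{Ca} in the homologically trivial case, and to Adem and Browder \cite{AB} in general.

Less is known for odd $p$ and unequal dimensions. Hanke \cite{Ha} proved the conjecture when $p$ exceeds three times the dimension of the product. Okutan and Yal\c{c}{\i}n \cite{OY} proved it when the dimensions have bounded differences and exceed a constant depending on that bound, on $k$ and on the group. Both hypotheses depend on the number of spheres. The bound $p^r\leq 2^{k(p-1)}$ follows from work of VandeBogert and Walker announced in \cite{V}, but it exceeds the conjectured bound on $r$ by a factor of order $p/\log p$.

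We say that a product $S^{n_1}\times\dots\times S^{n_k}$ is \emph{in the stable range} if the $n_i$ are odd and
$$3\leq n_1\leq\dots\leq n_k<2n_1\ .$$
We write $d$ for the number of distinct $n_i$.

\begin{thma}
Let $X$ be a finite-dimensional free $(\bZ/p)^r$-CW complex, homotopy equivalent to a product of $k$ spheres in the stable range. If $p\geq 48\lceil\log_3 d\rceil+60$, then $r\leq k$.
\end{thma}

Linear actions attain this bound. The condition on $p$ does not involve $k$, and it grows at most logarithmically with the dimension of a single sphere. For example, each prime $p>636$ works for all products in the stable range whose factors have dimension below $10^6$, however many factors there are. Theorem A is a special case of a statement about actions which need not be free.

\begin{thmb}
Let $p\geq 19$, and let $X$ be a finite-dimensional $(\bZ/p)^r$-CW complex, homotopy equivalent to a product of $k$ spheres in the stable range. Put $\ell=\lceil\log_3 d\rceil+1$. Then some isotropy subgroup has rank at least
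$$r-k\cdot\max\Big\{1,\ \frac{8\ell}{\lfloor p/6\rfloor-2}\Big\}\ .$$
\end{thmb}

These results fall short of the full conjecture. They say nothing about even-dimensional spheres, about dimensions differing by a factor of two or more, or about primes below 19.

When the dimensions differ, the sphere classes need not be transgressive. A differential can carry one of them to a multiple of another, and long chains of such differentials can produce further relations in the cohomology of the group. We use two devices to control this. The first shortens the chains by imposing additional equations, whose number is paid for by the syzygies that the chains force among the $k$-invariants. It is modelled on Thompson's replacement theorem \cite{T} and Laffey's bound for the number of generators of a $p$-group \cite{L}. The second is a filtration of the group algebra, obtained by embedding the group in the additive group of a field. Restriction to a shifted cyclic subgroup does not respect tensor products (see Carlson and Iyengar \cite{CI}), but this filtration does, so we can use the cup product. The comparison with the additive group is suggested by Friedlander's work \cite{F1}, \cite{F2}.

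Throughout, $p$ is an odd prime, $\bF$ is an algebraic closure of $\bF_p$, $E=(\bZ/p)^r$, and $I$ is the augmentation ideal of $\bF E$. Cohomology has coefficients in $\bF$, and $Z^{\leq j}$ denotes the canonical truncation of a cochain complex $Z$.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Restriction to a shifted cyclic subgroup}\label{one}

Let $\cO$ be a commutative $\bF$-algebra, and let $t$, $s$, $x$ have degrees $2$, $1$, $0$. Suppose that $K$ is a dg $\cO[t]$-module with an endomorphism $\theta$ of degree zero such that $\theta^p=0$. Define
$$M(K)=K[x]\otimes\Lambda(s),\qquad
D=d_K+(\theta-x)s+t\Big(\sum_{i=0}^{p-1}\theta^ix^{p-1-i}\Big)\frac{\partial}{\partial s}\ .$$
Then $D^2=-tx^p$, so $M(K)$ is a graded matrix factorization in the sense of Eisenbud \cite{E}. Morphisms and homotopies are $\cO[t,x]$-linear.

Every $y\in I\otimes\cO$ satisfies $y^p=0$. For a bounded complex $Z$ of $\bF E$-modules, let $M_y(Z)$ be the result of taking $K=Z\otimes\cO[t]$ and $\theta=y$. If $\cO=\bF$, then $M_y(Z)/x^p$ is the usual periodic resolution of $Z$, regarded as a complex over $\bF[x]/(x^p)$ by $x\mapsto y$.

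A \emph{norm} is a map of the form $t\sum_{i=0}^{p-1}\theta^i\eta\,\theta^{p-1-i}$, where $\eta$ is $\cO[t]$-linear of degree $-2$.

\begin{lemma}\label{model}
Suppose that $H^*(Z)$ is finite-dimensional and lies in odd degrees.
\begin{enumerate}
\item $M_y(Z)$ is homotopy equivalent to $M(V)$, where $V=H^*(Z)\otimes\cO[t]$ has zero differential and a suitable endomorphism $\theta$. Wherever $y$ specializes to zero, so does $\theta$.
\item For two such modules, every morphism $M(V)\to M(V')$ of degree zero is homotopic to $M(\varphi)$, for some $\varphi\colon V\to V'$ commuting with $\theta$. If $M(\varphi)$ is null-homotopic, then $\varphi$ is a norm.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $Z=H\oplus B\oplus B'$ as graded vector spaces, with $H\cong H^*(Z)$ and $d_Z\colon B'\cong B$. The component of $D$ from the $B'$-part to the $B$-part is invertible, because the other terms of $D$ preserve the degree in $Z$ and $Z$ is bounded. Gaussian elimination splits off a contractible summand. Since $H$ lies in odd degrees, what remains is a pair of maps
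$$\alpha\colon H\otimes\cO[t,x]\to H\otimes\cO[t,x]s,\qquad
\beta\colon H\otimes\cO[t,x]s\to H\otimes\cO[t,x]\ .$$
The map $\alpha$ is triangular with respect to the degree in $H$, with diagonal part $y-x$. Hence $\alpha$ is injective and its cokernel $V$ is free over $\cO[t]$ on $H$. Let $\theta$ be the action of $x$ on $V$. Then $\theta^p=0$, since $\alpha\beta=-tx^p$. The injective maps $\alpha$ and $\theta-x$ have the same image, so they differ by an automorphism. This identifies the pair with $M(V)$. When $y=0$ we have $\alpha=-x$. This proves (1).

A morphism of degree zero is a map of presentations of $V$ and $V'$, and induces a map $\varphi$ on cokernels. Its difference with $M(\varphi)$ induces zero, so it factors through $\alpha$, and this gives a homotopy. A null-homotopic morphism has the form $\alpha h_1+h_2\beta$ on the target of $\alpha$. By the formula for $\beta$ in $M(V)$, the induced map on cokernels is a norm.
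\end{proof}

Maps of degree zero preserve the filtration of $V$ by the submodules $V_{\leq j}=H^{\leq j}\otimes\cO[t]$, and a map of degree $-2$ lowers it strictly. For an interval of degrees $J=(j',j]$ put $V_J=V_{\leq j}/V_{\leq j'}$. When discussing ranks and matrix entries we set $t=1$.

\begin{corollary}\label{operators}
There is an $\cO$-linear map $b\mapsto\tilde b$ from $I\otimes\cO$ to the endomorphisms of $V$, such that $M(\tilde b)$ represents the action of $b$ on $M_y(Z)$. Each $\tilde b$ is nilpotent and commutes with $\theta$. The relations
$$\widetilde{bb'}=\tilde b\,\tilde b'\qquad\text{and}\qquad\tilde y=\theta$$
hold on $V_J$ if $J$ contains only one degree of $H^*(Z)$. They also hold on $V_J$ at any point of $\operatorname{Spec}\cO$ where $\theta^jV_J=0$ for some $j\leq p/2$.
\end{corollary}
\begin{proof}
Apply Lemma \ref{model} to a basis of $I$. The morphism $y-x$ is null-homotopic by $\partial/\partial s$, and so is $\theta-x$ on $M(V)$. Hence $\tilde y-\theta$ is a norm, as are $\widetilde{bb'}-\tilde b\tilde b'$ and $\tilde b^p$. Norms lower the filtration strictly, and they vanish on $V_J$ in both of the stated cases.
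\end{proof}

\section{An overview of the proof}\label{two}

Let $X$ be a finite-dimensional $E$-CW complex, homotopy equivalent to a product of $k$ spheres in the stable range. Let $A$ be its algebra of normalized singular cochains, and put
$$U=A^{\leq n_k},\qquad Z=U/\bF\ .$$
Since $n_k<2n_1$, the cohomology of $Z$ is spanned by the $k$ sphere classes.

In Section \ref{three} we define a polynomial map $y\colon\bF^r\to I$ with $y(0)=0$. Apply Section \ref{one} to $Z$ and $y$, with $\cO$ the polynomial ring of $\bF^r$. We obtain $V$ and a $k\times k$ matrix $\theta$ of polynomials. The cone of $U\to Z$ has cohomology $\bF$ in degree $-1$. By Lemma \ref{model}, the map from $Z$ to this cone is represented by a row $f$ of $k$ polynomials, with
$$f\theta=0\ .$$
This row plays the part of the $k$-invariants. Where $y=0$ the map is null-homotopic and $\theta=0$, so $f(0)=0$.

For $a\in\bF^r=E\otimes\bF$, let $E_a$ be the smallest subgroup of $E$ whose $\bF$-span contains $a$. Theorem B will follow from two statements.

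\begin{theorem}\label{variety}
Let $m=\lfloor p/6\rfloor\geq3$ and $\ell=\lceil\log_3d\rceil+1$. There is an irreducible subvariety $Y\subseteq\bF^r$, of dimension at least $r-k\cdot\max\{1,8\ell/(m-2)\}$, on which $f=0$ and $\theta^m=0$.
\end{theorem}

\begin{theorem}\label{criterion}
Suppose that $a\neq0$, $f(a)=0$ and $\theta(a)^m=0$, where $1\leq m\leq p/6$. Then $E_a$ has a fixed point in $X$.
\end{theorem}

Theorem \ref{variety} is proved in Sections \ref{four} and \ref{five}. For Theorem \ref{criterion} we use a filtration of $\bF E_a$ which assigns a \emph{height} to cohomology classes. There are three steps:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item We filter $U$ so that the sphere classes have heights between $0$ and $1/3$.
\item We extend the filtration to $A$ by attaching cells to a free algebra. Commutativity takes care of the quadratic relations, and the bound $1/3$ takes care of the higher ones.
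\item We show that a class killed in $H^*_{E_a}(X)$ has height at least $1$, and apply the localization theorem.
\end{enumerate}

\section{A filtration of the group algebra}\label{three}

\subsection{The elements $y(a)$}
We regard $\bF E$ as the dual of the algebra of functions $E\to\bF$. Let $a^{[i]}$ be the result of raising the coordinates of $a$ to the power $p^i$. Put $N=p^r$ and
$$\gamma(T)=\sum_{i=0}^N a^{[i]}T^{p^i}\ .$$
A function on $E$ is represented by a polynomial $\phi(u_1,\dots,u_r)$ of degree less than $N$. Define $\langle y(a),\phi\rangle$ to be the coefficient of $T^{p^N}$ in $\phi(\gamma(T))$.

This does not depend on the representative. Two representatives differ by $\sum\psi_j\cdot(u_j^p-u_j)$ with $\deg\psi_j<N$, and
$$\gamma_j^p-\gamma_j=(a_jT)^{p^{N+1}}-a_jT\ .$$
The exponent $p^N-1$ does not occur in $\psi_j(\gamma)$, because it is not a sum of fewer than $N$ powers of $p$. Clearly $y(a)\in I$, the map $y$ is polynomial, and $y(0)=0$.

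\begin{lemma}\label{top}
Let $a\neq0$ and $q=|E_a|$.
\begin{enumerate}
\item $y(a)\in\bF E_a$, and $\langle y(a),\lambda\rangle\neq0$ for every non-zero homomorphism $\lambda\colon E_a\to\bF_p$.
\item There is an injective homomorphism $z\colon E_a\to\bF$ such that $\langle y(a),z^n\rangle$ is zero for $n<q/p$ and non-zero for $n=q/p$.
\end{enumerate}
\end{lemma}
\begin{proof}
The construction commutes with linear changes of coordinates over $\bF_p$. Choose coordinates in which $E_a$ is a coordinate subspace. The remaining coordinates of $\gamma$ vanish, so $y(a)\in\bF E_a$. Also $\langle y(a),\lambda\rangle=\lambda(a)^{p^N}\neq0$.

Let $q=p^e$. The vectors $v_j=a^{[N-j]}$, for $0\leq j<e$, form a basis of $E_a\otimes\bF$. Otherwise they would span a smaller Frobenius-stable subspace containing $a$. Let $z$ be the coordinate dual to $v_{e-1}$. The inverse of Frobenius fixes each element of $E_a$ and carries $v_j$ to $v_{j+1}$. Looking at the last non-zero coordinate, we see that no non-zero element of $E_a$ lies in the span of $v_0,\dots,v_{e-2}$. Thus $z$ is injective. Finally $z(\gamma(T))$ has degree exactly $p^{N-e+1}$, which gives (2).
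\end{proof}

\subsection{The filtration}
For the rest of this section we replace $E$ by $E_a$, so that $q=p^r$, and write $y=y(a)$. The functions $z^n$, for $0\leq n<q$, form a basis of the functions on $E$. For $u\in\frac1q\bZ$ let
$$F^u=\{b\in\bF E\mid \langle b,z^n\rangle=0\text{ whenever }2n/q<u\}\ .$$
The filtration of functions by degree in $z$ respects products and coproducts. Hence the Rees algebra $R=\bigoplus_uF^u$ is a graded cocommutative Hopf algebra over $\bF[\tau]$. We call its grading the \emph{weight}. The element $\tau$ has weight $-1/q$.

The quotient $R/\tau$ is a truncated divided power algebra. For $0\leq i<r$ put $\omega_i=2p^i/q$, and choose $x_i\in F^{\omega_i}$ which is non-zero on $z^{p^i}$. By Lemma \ref{top} we may take $x_{r-1}=y$. Then
$$R=\bF[\tau][x_0,\dots,x_{r-1}]/(x_0^p,\dots,x_{r-1}^p)\ .$$
We write $\bF E=C\otimes Q$, where $C$ is generated by $y$ and $Q$ by the other $x_i$. Both are graded by weight, and $R_C=C[\tau]$ is a subalgebra of $R$.

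The \emph{height} of a homogeneous element is the sum of its cohomological degree and its weight. We have
\begin{equation}\label{ext}
\Ext^*_{R/\tau}(\bF,\bF)=\Lambda(s_0,\dots,s_{r-1})\otimes\bF[t_0,\dots,t_{r-1}],
\end{equation}
where $s_i$ has height $1-\omega_i$ and $t_i$ has height $2-p\omega_i$. All these heights are non-negative, and $t_{r-1}$ has height zero.

\subsection{Weighted complexes}
A \emph{weighted complex} is a complex $K$ of graded $R$-modules. Its underlying complex of $\bF E$-modules is $|K|=K/(\tau-1)$. We call $K$ \emph{finite} if $H^*(K)$ is finitely generated and free over $\bF[\tau]$. The \emph{heights of $K$} are then the heights of a homogeneous basis of $H^*(K)$. Let $\Ext^{n,u}$ denote morphisms of degree $n$ and weight $u$ in the derived category, and let $L/\tau$ denote the cone of $\tau$ on $L$. The same definitions apply over $R_C$.

\begin{lemma}\label{lift}
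Let $K$ and $L$ be finite weighted complexes over $R$ or $R_C$. Suppose that $\Ext^{0,u}(K,L/\tau)=0$ for all $u<0$. Then the map
$$\Ext^{n,0}(K,L)\to\Ext^n(|K|,|L|)$$
is surjective for $n=0$ and injective for $n=1$. The hypothesis holds if each height of $K$ is at most each height of $L$.
\end{lemma}
\begin{proof}
The target is the colimit of the groups $\Ext^{n,u}(K,L)$ under $\tau$. The first assertion follows from the long exact sequence for $\tau$.

The $x_i$ have positive weight. Hence $K$ and $L$ are finite extensions of shifts of the trivial module $\bF[\tau]$, one for each basis element of their cohomology. So $\Ext(K,L/\tau)$ is built from copies of \eqref{ext}, or of its analogue for $C$, each shifted by a height of $L$ minus a height of $K$. This proves the second assertion.
\end{proof}

\section{Commuting nilpotent operators}\label{four}

The next lemma combines the maximal rank argument of Flanders \cite{Fl} with the idea of Thompson replacement \cite{T}.

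\begin{lemma}\label{replace}
Let a finite-dimensional vector space $\fa_0$ over an infinite field act linearly on an $n$-dimensional space $W$ by commuting nilpotent operators. For each $\nu\geq2$ there is a subspace $\fa\subseteq\fa_0$, of codimension at most $8n/(\nu-1)$, such that $\fa^\nu W=0$.
\end{lemma}
\begin{proof}
For a subspace $\fa$, let $L=L(\fa)$ be least with $\fa^LW=0$, and suppose that $L\geq3$. Put $G_j=\fa^jW/\fa^{j+1}W$. Fix $1\leq i<L$, choose $v\in G_{i-1}$ for which $\fa v\subseteq G_i$ has maximal dimension, and let $\fa'\subseteq\fa$ be the annihilator of $v$. Its codimension is at most $\dim G_i$.

If $b\in\fa'$ and $v'\in G_{i-1}$, then $bv'\in\fa v$. Otherwise $\fa(v+\epsilon v')$ would have larger dimension for generic $\epsilon$. By commutativity $\fa'$ kills $\fa v$, so $(\fa')^2G_{i-1}=0$. It follows that $(\fa')^2G_j=0$ for all $j\geq i-1$, that is, $(\fa')^2\fa^jW\subseteq\fa^{j+3}W$. Therefore
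$$L(\fa')\leq L-g_i,\qquad g_i=\lfloor(L-i+1)/3\rfloor\ .$$
Now $\sum\dim G_i\leq n$ and $\sum g_i\geq(L+1)(L-2)/6$. Hence we can choose $i$ so that $g_i\geq1$ and $\fa'$ has codimension at most $g_i\,c(L)$ in $\fa$, where
$$c(L)=\frac{6n}{(L+1)(L-2)}\ .$$

Starting from $\fa_0$, repeat this step until $L\leq\nu$. Since $c$ is decreasing, all steps but the last contribute at most $\sum_{L>\nu}c(L)\leq6n/(\nu-1)$ to the codimension. The last contributes at most $(L/3)c(L)\leq2n/(\nu-1)$.
\end{proof}

\section{The choice of the subgroup}\label{five}

\begin{proof}[The proof of Theorem \ref{variety}]
Let $Y_0$ be an irreducible component of the zero set of $f$ which contains the origin. Let $w$ be the rank of $\theta$ at its generic point. In the local ring of $\bF^r$ at that point, the relation $f\theta=0$ expresses $w$ of the entries of $f$ in terms of the other $k-w$. By Krull's height theorem,
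\begin{equation}\label{waste}
\dim Y_0\geq r-k+w\ .
\end{equation}

For $1\leq j\leq\ell$, divide the $d$ degrees into consecutive blocks of size $3^{j-1}$, the last block possibly being shorter. Call these the blocks of \emph{level} $j$. Level $\ell$ has a single block. We construct irreducible closed subsets
$$Y_0\supseteq Y_1\supseteq\dots\supseteq Y_\ell\ni0,\qquad
\dim Y_j\geq\dim Y_{j-1}-\frac{8w}{m-2},$$
such that $\theta^mV_J=0$ on $Y_j$ for all blocks $J$ of level $j$.

Suppose that $Y_{j-1}$ has been constructed, and let $J$ have level $j$. Either $J$ is a single degree, or it is a union of at most three blocks of level $j-1$. In the second case $\theta^{3m}V_J=0$ on $Y_{j-1}$, and $3m\leq p/2$. In both cases Corollary \ref{operators} shows that, on $Y_{j-1}$, the operators $\tilde b$ commute on $V_J$ and $\tilde y=\theta$ there.

Over the function field $K$ of $Y_{j-1}$ put $W=\bigoplus_J\theta V_J$. The ranks of the diagonal blocks of a triangular matrix add up to at most its rank, and the rank of $\theta$ is at most $w$ on $Y_0$. Thus $\dim W\leq w$. The operators $\tilde b$ preserve $W$. Lemma \ref{replace}, with $\nu=m-1$, gives a subspace $\fa\subseteq I\otimes K$ of codimension $c\leq8w/(m-2)$ such that $\fa^{m-1}W=0$.

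The subspace $\fa$ defines a vector bundle over a dense open subset of $Y_{j-1}$. Let $\Sigma$ be its closure in $Y_{j-1}\times I$. Then $\Sigma$ is irreducible of dimension $\dim Y_{j-1}+\dim I-c$, and it contains $(0,0)$. At every point $(a,b)$ of $\Sigma$ we have $\tilde b^{m-1}\theta=0$ on each $V_J$.

Now impose the $\dim I$ equations $b=y(a)$. They hold at $(0,0)$. A component through this point has dimension at least $\dim Y_{j-1}-c$, and projects isomorphically onto a closed subset $Y_j$. On $Y_j$ we have $\theta^m=\tilde y^{m-1}\theta=0$ on each $V_J$, as required.

Take $Y=Y_\ell$. By \eqref{waste},
$$\dim Y\geq r-k+w-\frac{8\ell w}{m-2}\ .$$
Since $0\leq w\leq k$, this gives the stated bound.
\end{proof}

\section{Weights on the sphere classes}\label{six}

\emph{In this section and the next we fix $a$ and $m$ as in Theorem \ref{criterion}, replace $E$ by $E_a$, and specialize $V$ at $a$. Note that $p\geq7$.}

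We use three standard properties of free dg algebras. Homotopies extend from a free subalgebra. Module structures transfer along homotopy equivalences. Homotopic structures give quasi-isomorphic modules. In particular, the value of a homomorphism on a generator can be changed by a coboundary, by a homotopy which fixes the earlier generators.

\begin{proposition}\label{generators}
There is a finite weighted complex $\widetilde U$ with $|\widetilde U|\simeq U$, such that the unit has height $0$ and the other heights $h_1,\dots,h_k$ lie in $[0,1/3]$.
\end{proposition}
\begin{proof}
We first construct the complex over $R_C$, and then add the action of $Q$.

\medskip\noindent
\emph{Step 1.} By Corollary \ref{operators}, the operators $\tilde b$ make $\overline V=V/(t-1)$ into an $\bF E$-module on which $y$ acts as $\theta$. Filter it by the subspaces $F^u\overline V$. The description of $R$ shows that $F^{2m/p}$ is contained in the ideal $(y^m)$, which acts as zero. So the jumps of this filtration lie in $[0,1/3]$.

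Choose a basis of $\overline V$ adapted both to this filtration and to the filtration by degree. It lifts to a homogeneous $\bF[t]$-basis $e_1,\dots,e_k$ of $V$. Give $e_i$ the height $h_i$ at which it occurs in the first filtration, and give $x$, $s$, $t$ the weights $2/p$, $-2/p$, $-2$. Then $\theta$ raises weights by at least $2/p$, and $\tilde x_i$ raises them by at least $\omega_i$. Hence the differential of $M(V)/x^p$ preserves the resulting decreasing filtration.

Its Rees complex $\widetilde Z$ is a weighted complex over $R_C$, and $|\widetilde Z|\simeq Z$. Ordering the $e_i$ by height filters $\widetilde Z$ by $k$ resolutions of $\bF[\tau]$, all with cohomology in odd degrees. So $\widetilde Z$ is finite. After shifting all weights by one constant, its heights are $h_1,\dots,h_k$.

Since $f(a)=0$, we have $U\simeq\bF\oplus Z$ in the derived category of $C$. Let $L$ be a projective resolution of $\bF[\tau]\oplus\widetilde Z$ over $R_C$. Thus $|L|\simeq U$ over $C$.

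\medskip\noindent
\emph{Step 2.} We claim that for $i<r-1$ the action of $x_i$ on $U$ lifts to $\Ext^{0,\omega_i}(L,L)$. Its components with source $\bF$ vanish. Its component $Z\to Z$ is $M(\tilde x_i)$, which lifts by Step 1.

It remains to lift the component $Z\to\bF$. As $Z$ has odd cohomology, $\Ext^{0,u}(\widetilde Z,\bF[\tau]/\tau)$ is built from odd classes in $\Ext_C^*(\bF,\bF)$. These have height $1-2/p$. So the group vanishes for $u<1-2/p-1/3$, and in particular for $u<\omega_i\leq2/p^2$. Lemma \ref{lift} proves the claim.

\medskip\noindent
\emph{Step 3.} Let $\Omega_Q\to Q$ be the minimal free dg algebra resolution, graded by weight. Its generators are dual to a basis of $\Ext_Q^{\geq1}(\bF,\bF)$. A class of degree $n$ and height $h$ gives a generator of degree $1-n$ and height $1-h$. For $n=1$ these are the $x_i$. For $n\geq2$ we have $h\geq2-2/p$ by \eqref{ext}, so the generator has height at most $-1/3$.

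Transfer the action of $Q$ on $U$ to a homomorphism $\rho\colon\Omega_Q\to\End_C(|L|)$. We change $\rho$ by homotopies, one generator at a time, until it comes from a weight-preserving homomorphism to $\End_{R_C}(L)$. Step 2 does this for the $x_i$.

Let $g$ be a later generator. Then $\rho(dg)$ is already a weighted cocycle, and its underlying class is zero. Shifting $L$ by the degree and weight of $g$ gives a complex with heights at most $0$, so Lemma \ref{lift} applies. By injectivity, $\rho(dg)$ is the boundary of a weighted element. By surjectivity, this element can be chosen to differ from $\rho(g)$ by a coboundary. This completes the induction.

Now $L$ is a weighted module over $R_C\otimes\Omega_Q$, with underlying module quasi-isomorphic to $U$. Derived extension of scalars along the quasi-isomorphism $R_C\otimes\Omega_Q\to R$ gives $\widetilde U$.
\end{proof}

\section{Weights on the cochain algebra}\label{seven}

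\begin{proposition}\label{cochains}
There is a finite weighted complex $\widetilde A$ with $|\widetilde A|\simeq A$, such that the unit has height $0$ and all heights are non-negative.
\end{proposition}

We build a weighted dg algebra which follows the minimal model of $H^*(X)$ cell by cell. Tensor products are taken over $\bF[\tau]$, and $R$ acts through its coproduct.

\subsection{The model}
From now on $e_1,\dots,e_k$ denote the basis of sphere classes supplied by $\widetilde U$. The exterior algebra $H^*(X)$ is Koszul \cite{P}. Its minimal model $\Omega$ is the free algebra on generators $w_\mu$, indexed by the non-empty multisets $\mu$ of elements of $\{1,\dots,k\}$. We have $w_{\{i\}}=e_i$, and $dw_\mu$ is a signed sum of the products $w_{\mu'}w_{\mu''}$ over the splittings of $\mu$. If $\mu$ has size $j$, then $w_\mu$ has degree $\sum_{i\in\mu}n_i-(j-1)$.

Grade $\Omega$ by giving $w_\mu$ the weight $\sum_{i\in\mu}(h_i-n_i)$. Its height is then $\sum_{i\in\mu}h_i-(j-1)$. Since $0\leq h_i\leq1/3$, we have:
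\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item every monomial in the $e_i$ has height at least $0$;
\item $w_\mu$ has negative height if $j\geq2$;
\item $dw_\mu$ has height at most $0$ if $j\geq3$.
\end{enumerate}
A product of spheres is formal, so there is a quasi-isomorphism $\phi\colon\Omega\to A$ sending each $e_i$ to a representative. It need not be equivariant.

A \emph{realization} of a subalgebra $\Omega'\subseteq\Omega$ consists of a weighted dg algebra $B$ and two algebra maps
$$\iota\colon\Omega'[\tau]\to B,\qquad\psi\colon|B|\to A\ .$$
We require that $\iota$ be a weight-preserving quasi-isomorphism over $\bF[\tau]$, that $\psi$ be equivariant, and that $\psi|\iota|=\phi$ on $\Omega'$. We allow $\phi$ to change by homotopies during the construction.

\subsection{Attaching cells}\label{attach}
Suppose that $\Omega'$ contains the $e_i$ and is realized. Let $\Omega''$ be obtained by adding a set $\mathcal W$ of generators with boundaries in $\Omega'$. Suppose that we have a chain map $g\colon P\to B$ from a bounded above complex of graded projective $R$-modules, such that:
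\begin{itemize}
\item $H^*(P)$ is free over $\bF[\tau]$, with a basis mapping to the classes $\iota(dw)$ for $w\in\mathcal W$;
\item $\psi|g|$ is equivariantly null-homotopic.
\end{itemize}
Then $\Omega''$ is realized, as follows.

Freely adjoin $P[1]$ to $B$ along $g$, obtaining $B''$. The null-homotopy extends $\psi$. Over $\bF[\tau]$ the complex $P$ is the sum of its cohomology and a contractible complex. So $\iota$ extends to a quasi-isomorphism $\Omega''[\tau]\to B''$.

For $w\in\mathcal W$, the cocycle $\psi|\iota|(w)-\phi(w)$ is cohomologous to a combination of monomials in the $e_i$. By (a) and (b), each of these monomials has a $\tau$-multiple of the same weight as $w$. Subtracting their images from $\iota(w)$ composes $\iota$ with an automorphism, and turns the discrepancy into a coboundary. A homotopy of $\phi$ then removes it.

\subsection{The generators and the quadratic relations}
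Write $\widetilde U$ as the cone of a map $P[-1]\to\bF[\tau]$, where $P$ is a projective resolution of the part of positive degree. By projectivity, the equivalence $|\widetilde U|\simeq U$ is given by a unital chain map. Freely adjoining $P$ to $\bF[\tau]$ gives a realization $B$ of the free algebra on the $e_i$.

Let $(P\otimes P)^-$ be the summand on which the graded transposition acts by $-1$. This is a weighted complex of projectives, because $R$ is cocommutative and $p$ is odd. Since scalars are central, multiplication gives a chain map $(P\otimes P)^-\to B$. On cohomology it gives the classes $e_ie_j+e_je_i$.

Its composite with $\psi$ is null-homotopic by the cup-one product, which is equivariant and vanishes when one argument is the unit. By \S\ref{attach}, we can therefore add all the generators $w_\mu$ with $\mu$ of size two.

\subsection{The higher relations}
Let $\Omega_n$ be generated by the $w_\mu$ of size at most two and the other $w_\mu$ of degree less than $n$. Since all generators have degree at least $3$, this is a dg subalgebra. Let $W^n$ be the span of the generators of size at least three and degree $n$. The long exact sequence of the pair $(\Omega,\Omega_n)$ gives
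$$H^j(\Omega_n)=H^j(X)\quad(j\leq n),\qquad
H^{n+1}(\Omega_n)=H^{n+1}(X)\oplus dW^n,$$
with $dW^n\cong W^n$.

Suppose that $B$ realizes $\Omega_n$. Then $B^{\leq n}$ is finite, its heights are non-negative by (a), and $\psi$ gives $|B^{\leq n}|\simeq A^{\leq n}$. Let $K\subseteq H^{n+1}(B)$ be the $\bF[\tau]$-span of $\iota(dW^n)$. A homogeneous class lies in $K$ exactly when its image in $H^{n+1}(A)$ vanishes. So $K$ is an $R$-submodule. Let $B'\subseteq B^{\leq n+1}$ be its preimage. There is a triangle
$$B^{\leq n}\to B'\to K[-n-1]\to B^{\leq n}[1]\ .$$

The map $|B'|\to A^{\leq n+1}$ is zero on $H^{n+1}$, so it factors through $A^{\leq n}\simeq|B^{\leq n}|$. Hence the underlying triangle splits, and it has a section $\sigma$ whose composite with $\psi$ is zero.

By (c), the heights of $K[-n-1]$ are at most $0$. Lemma \ref{lift} therefore applies to $K[-n-1]$ and $B^{\leq n}$. By injectivity, the weighted triangle splits. By surjectivity, its section can be adjusted to have underlying map $\sigma$. Represent this section on a projective resolution of $K[-n-1]$ and apply \S\ref{attach}. We obtain a realization of $\Omega_{n+1}$.

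\begin{proof}[The proof of Proposition \ref{cochains}]
Continue until $n\geq n_1+\dots+n_k$, and put $\widetilde A=B^{\leq n}$.
\end{proof}

\section{The proof of Theorems A and B}

\begin{proof}[The proof of Theorem \ref{criterion}]
We keep $E=E_a$. Let $\overline A$ be the cone of the unit $\bF[\tau]\to\widetilde A$. By Proposition \ref{cochains}, all heights of $\overline A[-1]$ are at least $1$.

Suppose that $\zeta\in H^{2n}(E)$ maps to zero in $H^{2n}_E(X)=H^{2n}(E;A)$. Then $\zeta\colon\bF[-2n]\to\bF$ factors through $|\overline A[-1]|$. By Lemma \ref{lift}, this factorization lifts to a weighted map from a copy of $\bF[\tau]$ of degree $2n$ and height $1$. Thus $\zeta$ underlies a class of height $1$ in $\Ext_R^{2n}(\bF[\tau],\bF[\tau])$. But
$$\Ext^{2n}_{R_C}(\bF[\tau],\bF[\tau])=\bF[\tau]\,t^n$$
lies in heights at most $0$. Hence $\zeta$ restricts to zero on $C$.

For a non-zero homomorphism $\lambda\colon E\to\bF_p$, Lemma \ref{top}(1) shows that $C$ maps isomorphically to the group algebra of $E/\ker\lambda$. So the Bockstein of $\lambda$ restricts to a non-zero multiple of $t$. The product of all these Bocksteins therefore has non-nilpotent restriction to $C$, and by the previous paragraph it is not nilpotent in $H_E^*(X)$. The localization theorem for finite-dimensional $E$-CW complexes (see \cite[Chap.~3]{AP}) says that this product is nilpotent in $H^*_E(X)$ if $X^E$ is empty. Hence $X^E\neq\emptyset$.
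\end{proof}

\begin{proof}[The proof of Theorem B]
Take $Y$ as in Theorem \ref{variety}. We may assume that $\dim Y>0$. The $\bF$-spans of the subgroups of rank less than $\dim Y$ do not cover $Y$. So there is a point $a\in Y$ for which $E_a$ has rank at least $\dim Y$. By Theorem \ref{criterion}, the subgroup $E_a$ fixes a point of $X$.
\end{proof}

\begin{proof}[The proof of Theorem A]
The hypothesis says that $p\geq48\ell+12$, so $\lfloor p/6\rfloor-2\geq8\ell$. Theorem B gives an isotropy subgroup of rank at least $r-k$. The action is free, so $r\leq k$.
\end{proof}

\begin{remark}
The two restrictions in Theorem A enter at different places. The stable range ensures that the sphere classes can be separated from their products by a truncation. The logarithm comes only from Section \ref{five}, where the operators $\tilde b$ commute up to norms and Lemma \ref{replace} has to be applied $\ell$ times. We do not know whether a single application can be made to suffice. That would give Theorem A for all primes above an absolute constant.
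\end{remark}

\end{document}
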